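\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title{Sharp uniqueness criteria and stability for the planar Vlasov-Poisson system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which growth conditions $\|\rho\|_{L^p}\le\Theta(p)$ on the spatial density imply uniqueness of bounded solutions of the two-dimensional Vlasov-Poisson system. In the gravitational case the necessary and sufficient condition is $\int^\infty\Theta(p)^{-1/2}\,dp=\infty$. For exponential Orlicz spaces this extends the range $\alpha\ge1$ of Holding and Miot to the optimal range $\alpha\ge1/2$. In the repulsive case no condition is needed: every nonnegative datum in $L^1\cap L^\infty$ has a unique global solution in that class, which depends on the datum in a H\"older continuous way for the Wasserstein distance. For both signs we remove one logarithm from the known stability estimates, so that the dependence is Lipschitz when the densities are bounded. The positive results come from integrating the gradient of the force in time along characteristics.
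\end{abstract}

\section{Introduction}

This article asks which weak solutions of the planar Vlasov-Poisson system are determined by their initial data, and how they depend on them. The system is
\begin{equation}\label{VP}
\begin{cases}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\quad (t,x,v)\in[0,T]\times\R^2\times\R^2,\\
E=\gamma K*\rho,\quad K(x)=\dfrac{x}{|x|^2},\quad \rho(t,x)=\displaystyle\int_{\R^2}f(t,x,v)\,dv .
\end{cases}
\end{equation}
Here $f\ge0$ is the distribution of particles and $\rho$ is their spatial density. The interaction is repulsive for $\gamma=1$ and gravitational for $\gamma=-1$.

\medskip

Global classical solutions are due to Ukai and Okabe \cite{UO} in two dimensions and to Pfaffelmoser \cite{Pf} in three; for weak solutions see Arsenev \cite{Ar} and Lions and Perthame \cite{LP}. Most uniqueness criteria for rough solutions have the form
\begin{equation}\label{Theta}
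\|\rho(t)\|_{L^p}\le\Theta(p)\qquad\text{for all }p\ge1,\ t\in[0,T],
\end{equation}
with $\Theta:[1,\infty)\to[1,\infty)$ nondecreasing. Loeper \cite{Lo} treated bounded $\Theta$ and Miot \cite{Mi} treated $\Theta(p)=Cp$. Holding and Miot \cite{HM} proved Wasserstein stability for $\Theta(p)=Cp^{1/\alpha}$ with $\alpha\ge1$, that is, in the Orlicz space associated with $\exp(\tau^\alpha)-1$. Crippa, Inversi, Saffirio and Stefani \cite{CISS} extended this, under a concavity assumption, to
\begin{equation}\label{oldOsgood}
\int^\infty\frac{dp}{\sqrt{p\,\Theta(p)}}=\infty .
\end{equation}
Estimates in higher order Wasserstein distances were obtained by Iacobelli \cite{Ia}, Iacobelli and Junn\'e \cite{IJ}, and Junn\'e and Rege \cite{JR}. These results do not distinguish between two and three dimensions, or between the two signs. Criteria that require some regularity in $v$ can be found in \cite{LS,Ng}.

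Very recently, Huang, Wu and Xiong \cite{HWX} showed that in three dimensions uniqueness can fail, for both signs, for bounded data whose $m$-th velocity moment has an $m$-th root of order $m^a$ with $a>1/3$. This corresponds to $\Theta(p)=Cp^{3a}$, so the range $\alpha\ge1$ is optimal there. In \cite[Remark 1.4]{HWX} they announce, without a precise statement, that the sign is decisive in the plane, and they defer that case to a separate paper.

\medskip

We settle the planar case for bounded data. Theorem \ref{thm:main} removes the factor $p$ from \eqref{oldOsgood}. Theorem \ref{thm:rep} removes the assumption \eqref{Theta} altogether when $\gamma=1$. Theorem \ref{thm:non} shows that the criterion of Theorem \ref{thm:main} is exact when $\gamma=-1$.

\subsection{Main results}
\subsubsection{Preliminary definitions}

We write $\|\cdot\|_p$ for the $L^p$ norm, $p'$ for the conjugate exponent, and $|\cdot|$ for the Euclidean or operator norm.

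\paragraph{Weak solutions.} A weak solution is a weakly-$*$ continuous curve of positive measures of bounded mass which solves \eqref{VP} in the sense of distributions. We use this notion in two situations. Under \eqref{Theta}, the field is bounded and continuous. For a \emph{bounded} solution, meaning $f\in L^\infty([0,T];L^1\cap L^\infty(\R^4))$, the field is locally integrable. In both cases $Ef$ is well defined.

\paragraph{Wasserstein distance.} For positive measures of equal mass, $W_1(\mu,\nu)\in[0,\infty]$ is the infimum of $\int|z-z'|\,d\pi$ over their couplings $\pi$. Equivalently, it is the supremum of $\int\Phi\,d(\mu-\nu)$ over $\Phi\in C_c^\infty$ with $|\nabla\Phi|\le1$. For two solutions we set
\[W(t)=W_1(f_1(t),f_2(t)).\]

\subsubsection{Statements}

\begin{theorem}\label{thm:main}
Let $\gamma=\pm1$, and let $f_1,f_2$ be weak solutions of equal mass whose densities satisfy \eqref{Theta}. Assume that $f_1\in L^\infty([0,T];L^m(\R^4))$ for some $m>2$. There is a constant $C$, depending only on $\Theta$, $m$ and this norm, such that for $p\ge3$, $0<\eta\le e^{-p}$ and $W(0)\le\eta$,
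\begin{equation}\label{mainest}
\int_p^{|\ln\eta|}\frac{dq}{\sqrt{\Theta(q)}}\ge Ct\quad\Longrightarrow\quad W(t)\le C\sqrt{\Theta(p)}\,e^{-p}.
\end{equation}
Moreover, $f_1(0)=f_2(0)$ implies $f_1=f_2$ whenever
\begin{equation}\label{Osgood}
\int^\infty\frac{dp}{\sqrt{\Theta(p)}}=\infty .
\end{equation}
For $\Theta(p)$ proportional to $p^{1/\alpha}$ and $\eta=W(0)$ we have:
\begin{itemize}
\item If $\alpha=\infty$, then $W(t)\le Ce^{Ct}\eta$.
\item If $1/2<\alpha<\infty$, then $W(t)\le C\eta\,|\ln\eta|^{1/(2\alpha)}\exp\big(Ct|\ln\eta|^{1/(2\alpha)}\big)$.
\item If $\alpha=1/2$, then $W(t)\le C|\ln\eta|\,\eta^{\exp(-Ct)}$.
\end{itemize}
The last two bounds hold for $0<\eta\le e^{-3}$, as long as their right-hand sides are at most $1$.
\end{theorem}

\begin{remark}
The arguments of \cite{HM,CISS,JR} give the exponent $\frac12+\frac1{2\alpha}$ where we have $\frac1{2\alpha}$. For bounded densities they lose a factor $\exp(Ct\sqrt{|\ln\eta|})$, while our bound is linear, like that of Dobrushin \cite{Do} for Lipschitz kernels. Unlike \cite{HM}, we ask one of the two solutions to lie in $L^m$. We do not know whether this can be dropped.
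\end{remark}

\begin{remark}
If $\int e^{c|v|}f(0)<\infty$, then a bounded solution with bounded field satisfies \eqref{Theta} with $\Theta(p)=Cp^2$. Indeed, velocities change by a bounded amount, and $\int\rho^p\le C^p\int|v|^{2p-2}f$. Thus Theorem \ref{thm:main} covers exponential tails, where \cite{Mi,HM} need Gaussian ones.
\end{remark}

In the repulsive case we need no bound on the density, no moment and no regularity.

\begin{theorem}\label{thm:rep}
Let $\gamma=1$. For every nonnegative $f_0\in L^1\cap L^\infty(\R^4)$ and every $T>0$ there is exactly one bounded weak solution with datum $f_0$. If two data have equal mass, and their $L^1$ and $L^\infty$ norms are at most $M$, then
\[
\min\{1,W(t)\}\le C\,W(0)^{\exp(-Ct)/25}\qquad\text{for all }t\ge0,
\]
where $C$ depends only on $M$.
\end{theorem}

In the gravitational case, condition \eqref{Osgood} is necessary.

\begin{theorem}\label{thm:non}
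Let $\gamma=-1$ and $T>0$, and suppose that \eqref{Osgood} fails. Then there is a nonnegative $f_0\in L^1\cap L^\infty(\R^4)$, with $\int(|x|+|v|)^8f_0<\infty$, which is the datum of two distinct bounded weak solutions satisfying \eqref{Theta}. In particular, uniqueness fails for every $\alpha<1/2$.
\end{theorem}

The factor $p$ in \eqref{oldOsgood} is the Calder\'on-Zygmund constant in the estimate of $\nabla E$. We show that in the plane, along a trajectory, $\nabla K*\rho$ is the sum of a nonnegative matrix controlled by the local density, a time derivative, and a bounded term. Trading a spatial derivative for a derivative along characteristics is an idea familiar from Glassey and Strauss \cite{GS}. Once this is done, Theorem \ref{thm:main} follows the second-order scheme of \cite{Mi,HM}.

The remark in \cite{HWX} led us to exploit the sign of the first term. For $\gamma=1$ it excludes conjugate points on short time intervals. This gives dispersion, an estimate of the type of Castella and Perthame \cite{CP}, and a Sobolev bound on the flow.

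Theorem \ref{thm:non} uses the architecture of \cite{HWX}: fast beams amplify the displacement of slow packets, the packets are selected by a fixed point, and each packet passes its displacement to the next scale through a dipole field. Related cascades for the Euler equations appear in \cite{Ch,HQSZ}. In the plane a beam can only exert a monotone force, and reaching the exact threshold allows only a constant loss at each scale. Our scales are placed one after another along a line, so the densities are locally bounded and the cascade starts at spatial infinity.

\medskip

The paper is organized as follows. Section \ref{sec:2} contains the decomposition of $\nabla K$ and the proof of Theorem \ref{thm:main}. Theorem \ref{thm:rep} is proved in Section \ref{sec:3} and Theorem \ref{thm:non} in Section \ref{sec:4}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:2}

\subsection{A decomposition for the Newton kernel}

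For $y,w\in\R^2$ and $\delta>0$ we set
\[
r=\sqrt{|y|^2+\delta^2},\qquad D=r^2+|w|^2,\qquad K_\delta(y)=\frac y{r^2},\qquad k_\delta=|K-K_\delta|=\frac{\delta^2}{|y|r^2}.
\]
The matrix $\nabla K_\delta$ is symmetric, $|\nabla K_\delta|\le r^{-2}$, and $0\le\delta\dv K_\delta=2\delta^3r^{-4}\le2k_\delta$. By scaling, for $5/2\le p<\infty$,
\begin{equation}\label{scaling}
\|k_\delta\|_{p'}\le C\delta^{1-2/p},\qquad \|K(\cdot-h)-K\|_{p'}=C_p|h|^{1-2/p},
\end{equation}
where the first constant does not depend on $p$.

\begin{lemma}\label{lem:dec}
Let $y\in W^{2,\infty}([0,T];\R^2)$, let $w=\dot y$, and let $\delta$ be a positive Lipschitz function of time. Then $\nabla K_\delta(y)=a+\dot b+c$, where $a,b,c$ are symmetric matrices, $b$ is Lipschitz, and
\[
0\le a\le\dv K_\delta(y)\,\mathrm{Id},\qquad |b|\le\frac1{r\sqrt D},\qquad
|c|\le\frac3D+\frac{3|\dot w|}{rD}+\frac{4|\dot\delta|}{\delta\, r\sqrt D}.
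\]
\end{lemma}

\begin{proof}
Let $Q(k,w)=k\otimes w+w\otimes k-(k\cdot w)\mathrm{Id}$, so that $|Q(k,w)|=|k||w|$. Every symmetric $2\times2$ matrix $S$ satisfies
\[
|w|^2S=(\operatorname{tr}S)\,w^\perp\otimes w^\perp+Q(Sw,w),
\]
as one checks for $w=e_1$. We take $S=\nabla K_\delta(y)$ and
\[
a=\frac{\operatorname{tr}S}{D}\,w^\perp\otimes w^\perp,\qquad b=\frac{Q(K_\delta(y),w)}D .
\]
The term $Q(Sw,w)/D$ appears in $\dot b$, and therefore
\[
c=S-a-\dot b=\frac{r^2S}D-\frac{Q(K_\delta(y),\dot w)}D+\frac{2(y\cdot w+w\cdot\dot w)}D\,b-\dot\delta\,\partial_\delta b .
\]
The bounds follow from $|b|\le|w|/(rD)$ and $|\delta\,\partial_\delta b|\le4|w|/(rD)$.
\end{proof}

The singularities of $b$ and $c$ are integrable in phase space.

\begin{lemma}\label{lem:int}
Let $2<m<\infty$ and $0\le\kappa\le1$, with $(2+\kappa)m'<4$. For $g=g(y,w)\ge0$ we have, uniformly in $\delta$,
\[
\iint\frac{g}{r^\kappa D}\le C(\|g\|_1+\|g\|_m),\qquad \iint\frac g{r\sqrt D}\le C\|g\|_m+\iint\frac gr .
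\]
\end{lemma}

\begin{proof}
The first kernel is at most $1$ for $|y|\ge1$. On $\{|y|\le1\}$ the integral of its $m'$-th power is at most $C\int_{|y|\le1}|y|^{2-(2+\kappa)m'}dy<\infty$. The second kernel is at most $1/r$ where $D\ge1$. Elsewhere $|y|,|w|\le1$, and it is at most $(|y||w|)^{-1}$, which lies in $L^{m'}_{\rm loc}$.
\end{proof}

\subsection{Lagrangian formulation and the Wasserstein distance}

We may assume $m<\infty$ and $W(0)<\infty$. Fix $\kappa\in(0,1/2)$ with $(2+\kappa)m'<4$. By \eqref{Theta} and \eqref{scaling},
\begin{equation}\label{holder}
|K|*\rho_j\le C,\qquad |E_j(t,x)-E_j(t,x')|\le C|x-x'|^{1-\kappa}.
\end{equation}
We use the superposition principle \cite{AC}: a positive finite measure solution of a continuity equation whose vector field has at most linear growth is the family of time marginals of a measure on integral curves. Gluing the two measures along an optimal coupling of the data, we get a measure $\pi$ on pairs of curves $(X_1,X_2)$ such that
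\[
\ddot X_j=E_j(t,X_j),\qquad f_j(t)=(X_j(t),\dot X_j(t))_\#\pi .
\]
As in \cite{HM}, we set
\[
\xi=X_1-X_2,\qquad \cX(t)=\int|\xi(t)|\,d\pi,\qquad \cV(t)=\int|\dot\xi(t)|\,d\pi .
\]
These quantities are finite, $\cX(0),\cV(0)\le W(0)$, and $W\le\cX+\cV$. The function
\[
\psi(\delta)=\delta+\inf_{p\ge3}\Theta(p)\,\delta^{1-2/p}
\]
is concave, increasing and continuous on $[0,\infty)$, with $\psi(0)=0$.

\begin{lemma}\label{lem:XV}
We have $\displaystyle\cV(t)\le C_0\Big(W(0)+\int_0^t\big(\psi(\cX)+\cV\big)\,ds\Big)$.
\end{lemma}

\begin{proof}
Let $\eps>0$ and $\delta=|\xi|+\eps$. Primes refer to a second pair of curves. With $y_j=X_j-X_j'$ we have $y_1-y_2=\xi-\xi'$ and $\ddot\xi=\gamma\int(K(y_1)-K(y_2))\,d\pi'$. We claim that
\begin{equation}\label{taylor}
\big|K(y_1)-K(y_2)-\nabla K_\delta(y_1)\xi+\nabla K_{\delta'}(y_1)\xi'\big|\le C\sum_{j=1,2}(k_\delta+k_{\delta'})(y_j).
\end{equation}
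Let $\bar\delta=\max(\delta,\delta')$. If $|y_1|\ge4\bar\delta$, Taylor's formula bounds the left-hand side by $C\bar\delta^2|y_1|^{-3}$. Otherwise $|y_1|,|y_2|\le6\bar\delta$, and each of the four terms is at most $|y_1|^{-1}+|y_2|^{-1}$. This proves \eqref{taylor}.

By \eqref{scaling}, $\int k_\delta(y_j)\,d\pi'\le C\psi(\delta)$. We integrate \eqref{taylor} and use the symmetry between the two pairs:
\[
\cV(t)\le\cV(0)+2\iint\Big|\int_0^t\nabla K_\delta(y_1)\xi\,ds\Big|\,d\pi'd\pi+C\int_0^t\!\!\int\psi(\delta)\,d\pi\,ds .
\]
Lemma \ref{lem:dec}, applied to $y=y_1$, gives
\[
\int_0^t\nabla K_\delta(y_1)\xi\,ds=\big[b\xi\big]_0^t+\int_0^t(a\xi-b\dot\xi+c\xi)\,ds .
\]
When the unprimed pair is fixed, the law of $(y,w)$ under $\pi'$ is a reflected translate of $f_1(s)$. Moreover $|\dot w|\le Cr^{1-\kappa}$ by \eqref{holder}, and $|\dot\delta|\le|\dot\xi|$. Hence Lemma \ref{lem:int} and the bound $\delta\dv K_\delta\le2k_\delta$ give
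\[
\int|b|\,d\pi'\le C,\qquad\int|a\xi|\,d\pi'\le C\psi(\delta),\qquad\int|c\xi|\,d\pi'\le C(|\xi|+|\dot\xi|).
\]
By Jensen's inequality, and letting $\eps\to0$, we obtain
\[
\cV(t)\le\cV(0)+C(\cX(0)+\cX(t))+C\int_0^t(\psi(\cX)+\cV)\,ds .
\]
It remains to use $\cX(t)\le\cX(0)+\int_0^t\cV$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} completed}

Let $\eta>0$ with $\eta\ge W(0)$, and define $u$ by
\[u(0)=\eta,\qquad u'(t)=C_0\Big(\eta+\int_0^t(\psi(\cX)+\cV)\,ds\Big).\]
Then $\cV\le u'$ and $\cX\le u$. The function $U=u'-C_0u$ vanishes at $0$ and satisfies $U'\le C_0\psi(u)$. Thus $(U_+^2)'\le2C_0\psi(u)u'$, and $U_+^2\le2C_0u\psi(u)$. Since $\psi(u)\ge u$,
\begin{equation}\label{ode}
u'\le C\sqrt{u\psi(u)},\qquad W\le u+u'\le C\sqrt{u\psi(u)} .
\end{equation}
For $u\le e^{-3}$, the choice $p=|\ln u|$ gives $\psi(u)\le9u\,\Theta(|\ln u|)$. So $G=-\ln u$ satisfies $G'\ge-C\sqrt{\Theta(G)}$ as long as $G\ge3$. The hypothesis in \eqref{mainest} therefore forces $u(t)\le e^{-p}$, and \eqref{mainest} follows from \eqref{ode}.

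If $W(0)=0$ and \eqref{Osgood} holds, that hypothesis is satisfied for any given $p$ once $\eta$ is small. Hence $W(t)^2\le Ce^{-p}\psi(e^{-p})$ for every $p$, and $W=0$.

If $\Theta$ is bounded, then $\psi(u)\le Cu$ and \eqref{ode} is linear. The two remaining bounds are \eqref{mainest} with $p=|\ln\eta|-Ct|\ln\eta|^{1/(2\alpha)}$ and $p=e^{-Ct}|\ln\eta|$, respectively. \qed

\section{Proof of Theorem \ref{thm:rep}}\label{sec:3}

In this section $\gamma=1$, we write $\|\phi\|_*=\max(\|\phi\|_1,\|\phi\|_\infty)$, and constants depend only on $M$. We shall compare an arbitrary weak solution with a solution of a regularized system.

\subsection{Estimates for the regularized flow}

Let $f_0\ge0$ with $\|f_0\|_*\le M$, and let $0<\eps\le1$. The kernel $K_\eps$ is smooth and bounded together with its derivatives. So the system with $K_\eps$ in place of $K$ has a global solution $f^\eps(t)=(Z_t)_\#f_0$, with density $\rho^\eps$ and field $E^\eps=K_\eps*\rho^\eps$; see \cite{Do}. The flow $Z_t=(X_t,V_t)$ is smooth in $z=(x,v)$ and preserves volume. We put $Z_{t,s}=(X_{t,s},V_{t,s})=Z_t\circ Z_s^{-1}$.

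Along the trajectory issued from $z$, let $H(t)=\nabla E^\eps(t,X_t)$ and $J(t,s)=(\partial_vX_{t,s})(Z_s)$. Then
\[
\partial_t^2J(t,s)=H(t)J(t,s),\qquad J(s,s)=0,\qquad\partial_tJ(s,s)=\mathrm{Id}.
\]
For $\phi\ge0$ on $\R^4$ let $\rho_\phi(t)=(X_t)_\#\phi$. Finally, set
\[
\cE(t)=\sup_x\int\frac{\rho^\eps(t,x')\,dx'}{\sqrt{|x-x'|^2+\eps^2}},\qquad\text{so that }\|E^\eps(t)\|_\infty\le\cE(t)\le M/\eps .
\]

\begin{lemma}\label{lem:disp}
There is $\tau=\tau(M)\in(0,1]$ such that, for $0\le s<t\le\tau$ and $g,h,\phi\ge0$,
\begin{gather}
|J(t,s)\nu|\ge\tfrac12(t-s)|\nu|\qquad\text{for all }\nu\in\R^2,\ z\in\R^4,\label{jac}\\
\frac{t-s}2\int g(X_t)h(X_s)\,dz\le\int|J(t,s)|\,g(X_t)h(X_s)\,dz\le\frac2{t-s}\|g\|_1\|h\|_1,\label{disp}\\
\int_0^\tau\|\rho_\phi\|_{5/2}^{5/3}\,dt\le C\|\phi\|_*^{5/3},\qquad\int_0^\tau\cE^2\,dt\le C_1 .\label{stri}
\end{gather}
\end{lemma}

\begin{proof}
\emph{Step 1. On any interval $[0,\tau]$, \eqref{jac} implies \eqref{disp} and \eqref{stri}, with constants independent of $\tau$.} Since $E^\eps$ is bounded, the map $v\mapsto X_{t,s}(x,v)$ is proper. It is a local diffeomorphism by \eqref{jac}, hence a diffeomorphism of $\R^2$. So $z\mapsto(X_s,X_t)$ is a diffeomorphism of $\R^4$ with Jacobian $|\det J|$. As $J$ is a $2\times2$ matrix, $|\det J|\ge\frac12(t-s)|J|$. This gives \eqref{disp}.

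For \eqref{stri} we adapt the duality argument of \cite{CP}. By monotone convergence and homogeneity, we may take $\phi$ compactly supported with $\|\phi\|_*=1$. Let
\[
G_t=\rho_\phi(t,X_t),\qquad u(t)=\int\rho_\phi^{5/2}dx=\int\phi\,G_t^{3/2}dz,\qquad S=\int_0^\tau u^{2/3}dt<\infty.
\]
H\"older's inequality and \eqref{disp} yield
\[
\int\phi\,G_t^{3/2}G_s^{3/2}\le\Big(\int G_t^{5/2}G_s^{5/2}\Big)^{3/7}\big(u(t)u(s)\big)^{2/7}\le\frac{C(u(t)u(s))^{5/7}}{|t-s|^{6/7}} .
\]
We write $S=\int\phi\int_0^\tau u^{-1/3}G_t^{3/2}\,dt\,dz$. The Cauchy-Schwarz and Hardy-Littlewood-Sobolev inequalities give
\[
S^2\le C\int_0^\tau\!\!\int_0^\tau\frac{(u(t)u(s))^{8/21}}{|t-s|^{6/7}}\,ds\,dt\le C\|u^{8/21}\|_{7/4}^2=CS^{8/7}.
\]
Hence $S\le C$. The second bound in \eqref{stri} follows from $\cE^2\le C\|\rho^\eps\|_1^{1/3}\|\rho^\eps\|_{5/2}^{5/3}$. This fixes $C_1$.

\emph{Step 2. If $\int_0^\tau\cE^2\le2C_1$ and $\tau$ is small in terms of $M$, then \eqref{jac} holds.} We apply Lemma \ref{lem:dec} with $\delta=\eps$ and $y=X_t(z)-X_t(z')$, for which $|\dot w|\le2\cE$, and integrate against $f_0(z')\,dz'$. By Lemma \ref{lem:int} with $m=5$,
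\[
H=\mathsf A+\dot{\mathsf B}+\mathsf C,\qquad\mathsf A\ge0,\qquad|\mathsf B|+|\mathsf C|\le C(1+\cE).
\]
In particular $\|\mathsf B\|_{L^2(0,\tau)}+\|\mathsf C\|_{L^1(0,\tau)}\le C_2$. Let $\xi(t)=J(t,s)\nu$ and $\mathcal I=\int_s^t|\dot\xi|^2$, so that $|\xi|^2\le(t-s)\mathcal I$ on $[s,t]$. We discard $\mathsf A$ and integrate $\dot{\mathsf B}$ by parts. If $3C_2\sqrt\tau\le1$, we find
\begin{align*}
\xi(t)\cdot\dot\xi(t)=\mathcal I+\int_s^t\xi\cdot H\xi&\ge\big(1-3C_2\sqrt{t-s}\big)\mathcal I-|\mathsf B(t)||\xi(t)|^2\\
&\ge\Big(\frac1{t-s}-\frac{3C_2}{\sqrt{t-s}}-|\mathsf B(t)|\Big)|\xi(t)|^2 .
\end{align*}
It follows that $|\xi(t)|\ge(t-s)|\nu|\exp(-7C_2\sqrt\tau)$, which gives \eqref{jac} for small $\tau$.

Since $t\mapsto\int_0^t\cE^2$ is continuous, the two steps prove the lemma.
\end{proof}

Because $\|f^\eps(t)\|_*$ is conserved, the lemma applies on every interval of length $\tau$. The kernel $K_\eps$ is the convolution of $K$ with the probability density $\dv K_\eps/2\pi$. Hence \eqref{stri}, interpolation with $L^1$ and the Calder\'on-Zygmund inequality give
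\begin{equation}\label{gradE}
\int_0^\tau\|\rho_\phi\|_2^2\,dt\le C\|\phi\|_*^2,\qquad
\int_0^\tau\Big(\|\nabla E^\eps\|_2^2+\|\nabla E^\eps\|_{L^{5/3}\cap L^{5/2}}^{5/3}\Big)dt\le C.
\end{equation}

\begin{lemma}\label{lem:sob}
For $0\le s<t\le\tau$, $1\le q\le\infty$ and $g,h,\phi\ge0$,
\begin{gather}
\int\phi\,|\nabla Z_t|\,dz\le C\|\phi\|_*,\label{sob}\\
\int\phi\,|J(t,s)|\,g(X_t)h(X_s)\,dz\le C\|\phi\|_*(t-s)^{1-2/q}\|g\|_q\|h\|_q.\label{bil}
\end{gather}
\end{lemma}

\begin{proof}
Let $\|\phi\|_*=1$. Suppose that $\ddot\xi=H\xi$, and let $\xi_0(t)=\xi(s)+(t-s)\dot\xi(s)$. Duhamel's formula reads $\xi(t)=\xi_0(t)+\int_s^tJ(t,t')H(t')\xi_0(t')\,dt'$. Therefore
\[
\int_s^t|\ddot\xi|\le\Gamma\sup_{[s,t]}|\xi_0|,\qquad
\Gamma=\int_0^\tau|H|\,dt'+\iint_{0<t''<t'<\tau}|H(t')|\,|J(t',t'')|\,|H(t'')|\,dt''dt' .
\]
Consequently $|J(t,s)|\le(t-s)(1+\Gamma)$ and $|\nabla Z_t|\le C(1+\Gamma)$. Set
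\[N=\sup_{0\le s<t\le\tau}\frac1{t-s}\int\phi\,|J(t,s)|\,dz,\]
which is finite since $\nabla E^\eps$ is bounded. By H\"older's inequality and \eqref{disp}, the left-hand side of \eqref{bil} is at most
\begin{equation}\label{bilN}
\big(N(t-s)\big)^{1/q'}\Big(\frac2{t-s}\Big)^{1/q}\|g\|_q\|h\|_q .
\end{equation}
We use this with $q=2$ to estimate the double integral in $\Gamma$. By \eqref{gradE},
\[
N\le\int\phi\,(1+\Gamma)\,dz\le1+\int_0^\tau\|\rho_\phi\|_2\|\nabla E^\eps\|_2\,dt+\sqrt{2N}\Big(\int_0^\tau\|\nabla E^\eps\|_2\,dt\Big)^2\le C+C\sqrt N .
\]
So $N\le C$ and $\int\phi\,(1+\Gamma)\le C$. This proves \eqref{sob}, and \eqref{bil} follows from \eqref{bilN}.
\end{proof}

\subsection{Comparison with an arbitrary bounded solution}

We measure fields in $\cY=L^{5/3}(\R^2)+L^{5/2}(\R^2)$, the dual of $L^{5/2}\cap L^{5/3}$. Since $K\in\cY$, the field of any bounded solution is bounded in $\cY$.

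\begin{lemma}\label{lem:comp}
Let $f$ be a weak solution on $[0,\tau]$, or on a shorter interval, with $\|f(t)\|_*\le M$. Its datum may differ from $f_0$. Let $\tilde f(t)=(Z_t)_\#f(0)$, with density $\tilde\rho$. Then
\begin{equation}\label{compE}
\bar e:=\sup_t\|E-E^\eps\|_\cY\le C\sup_t\|K*\tilde\rho-E^\eps\|_\cY .
\end{equation}
Moreover, for $\Phi\in C_c^\infty(\R^4)$,
\begin{equation}\label{compf}
\Big|\int\Phi\,(f-\tilde f)(t)\Big|\le C\|\nabla\Phi\|_\infty\Big(\bar e+\int_0^t\!\!\int_{\supp\Phi\circ Z_{t,s}}f\,|E-E^\eps|\,dz\,ds\Big).
\end{equation}
\end{lemma}

\begin{proof}
Testing the equation with $\Phi\circ Z_{t,s}$ gives
\begin{equation}\label{duh}
\int\Phi\,(f-\tilde f)(t)=\int_0^t\!\!\int f\,(E-E^\eps)\cdot\nabla_v(\Phi\circ Z_{t,s})\,dz\,ds .
\end{equation}
Along each trajectory, $|\partial_vZ_{t,s}|\le2+2\int_s^t|H(t')||J(t',s)|\,dt'$. We apply \eqref{bil} with $\phi=f(s)\circ Z_s$ and $q=5/3,\,5/2$. For each $s$, the integral term then contributes at most
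\[
C\|\nabla\Phi\|_\infty\,\bar e\int_s^t(t'-s)^{-1/5}\|\nabla E^\eps(t')\|_{L^{5/3}\cap L^{5/2}}\,dt'\le C\|\nabla\Phi\|_\infty\,\bar e,
\]
by \eqref{gradE}. This proves \eqref{compf}.

Next we show that \eqref{duh} also holds for $\Phi=\varphi(x)$ with $\varphi\in C_c^\infty(\R^2)$. We test with $\varphi(X_{t,s})\chi(v/R)$, where $\chi$ is a cut-off equal to $1$ near the origin and supported in the unit ball. For $q\in\{5/3,5/2\}$ and $h\in L^q$, H\"older's inequality and \eqref{disp} give
\[
\int_{|v|\le R}f\,|h(x)|\,|\varphi(X_{t,s})|\,dz\le C_\varphi\|f\|_{q'}\|h\|_q\min\{R,(t-s)^{-1}\}^{2/q}.
\]
So the term in which the derivative falls on $\chi$ is $O(R^{-1}R^{1/5})$. The other terms converge as $R\to\infty$, by \eqref{bil} and dominated convergence. Using \eqref{bil} once more,
\[
\Big|\int\varphi\,(\rho-\tilde\rho)(t)\Big|\le C\|\nabla\varphi\|_{L^{5/3}\cap L^{5/2}}\,B(t),\qquad B(t)=\int_0^t\frac{\|(E-E^\eps)(s)\|_\cY}{(t-s)^{1/5}}\,ds .
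\]
By the Hahn-Banach theorem, $(\rho-\tilde\rho)(t)=\dv j$ with $\|j\|_\cY\le CB(t)$. The fields $K*(\rho-\tilde\rho)$ and $2\pi\nabla\Delta^{-1}\dv j$ lie in $\cY$ and have the same curl and divergence, so they coincide. The Calder\'on-Zygmund inequality gives
\[
\|(E-E^\eps)(t)\|_\cY\le\|(K*\tilde\rho-E^\eps)(t)\|_\cY+CB(t).
\]
Gr\"onwall's lemma for the integrable kernel $(t-s)^{-1/5}$ now yields \eqref{compE}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rep} completed}

\emph{Existence.} By \eqref{stri}, $E^\eps$ is bounded in $L^2([0,T];L^\infty)$. Hence the curves $f^\eps$ are uniformly tight and narrowly equicontinuous. Along a subsequence, $f^\eps(t)\to f(t)$ narrowly for every $t$, with $\|f(t)\|_*\le M$. By \eqref{scaling}, $E^\eps(t)\to E(t)$ boundedly in $L^{5/3}_{\rm loc}$. Thus $f$ is a bounded weak solution. It conserves mass, and its density inherits the first bound in \eqref{stri}.

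\emph{Uniqueness.} Let $f$ be any bounded solution with datum $f_0$, and choose $M\ge\sup_t\|f(t)\|_*$. In Lemma \ref{lem:comp} we have $\tilde f=f^\eps$, so $\bar e\le C\|k_\eps\|_{5/3}\le C\eps^{1/5}$. The supports in \eqref{compf} stay in a bounded set independent of $\eps$. Hence $f^\eps(t)\to f(t)$ in distributions for $t\le\tau$. This determines $f$ on $[0,\tau]$, and we iterate.

\emph{Stability.} Let $0<W(0)\le1$ and $t\le\tau$. We take $f_0=f_1(0)$ and $f=f_2$. Let $\Phi\in C_c^\infty$ with $|\nabla\Phi|\le1$, let $\Psi=\Phi\circ Z_t$, and let $\Psi_\delta$ be its mollification at a scale $\delta\le1$. Applying \eqref{sob} to translates of the mollifier and of $f_j(0)$, we get
\[
\|\nabla\Psi_\delta\|_\infty\le C\delta^{-4},\qquad\int f_j(0)\,|\Psi-\Psi_\delta|\le C\delta .
\]
The choice $\delta=W(0)^{1/5}$ gives $W_1(\tilde f(t),f^\eps(t))\le CW(0)^{1/5}$. By \eqref{scaling} and Jensen's inequality,
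\[
\|K*\tilde\rho-E^\eps\|_{5/3}\le C\,W_1(\tilde f,f^\eps)^{1/5}+C\eps^{1/5}\le C\,W(0)^{1/25}+C\eps^{1/5}.
\]
By uniqueness, $\rho_2$ is bounded in $L^1([0,\tau];L^{5/3}\cap L^{5/2})$. So \eqref{compf} gives $W_1(f_2(t),\tilde f(t))\le C\bar e$. We use \eqref{compE} and let $\eps\to0$ to obtain $W(t)\le CW(0)^{1/25}$ on $[0,\tau]$. Iterating over $k$ intervals gives $\min\{1,W(t)\}\le C^{25/24}W(0)^{25^{-k}}$ for $t\le k\tau$, which proves the theorem. \qed

\section{Proof of Theorem \ref{thm:non}}\label{sec:4}

Now $\gamma=-1$. In this section superscripts $i=1,2$ label the two solutions, and subscripts $1,2$ label coordinates.

The datum is a sum of \emph{levels} $n\ge n_0$. Level $n$ occupies a vertical strip around $ne_1$, and consists of a slow \emph{cloud} and a fast vertical \emph{beam}. The cloud $n+1$ has different positions in the two solutions, and its attraction separates the two copies of the cloud $n$ very slightly. The beam $n$ then runs through this cloud and amplifies the separation. We obtain both solutions at once, as a fixed point in a convex set that encodes this scenario.

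\subsection{A horseshoe produced by a monotone force}

Let $A$ be a large absolute constant. For integers $|l|\le A/25$ and $0<a\le9$, let $I_l^a$ be the closed interval of center $20l/A$ and radius $a/A$. For fixed $a$ these intervals are disjoint and contained in $[-1,1]$, and there are at least $A/15$ of them. Fix $h\in C_c^\infty(\R)$ with $h(q)=Aq-20l$ on $I_l^9$, and set
\[
\mathcal H(q,\dot q)=\big(q+\dot q+h(q),\ \dot q+h(q)\big).
\]

\begin{lemma}\label{lem:model}
There exist $L\in[1,2]$ and $0\le\sigma\in C_c^\infty((0,L)\times\R)$ with the following property. Let $g(s,q)=2\pi\int_0^q\sigma(s,q')\,dq'$. On $[-4,4]^2$, each component of the time-$L$ map of $\ddot q=-g(s,q)$, and of its differential, is within $1/10$ of the corresponding one for $\mathcal H$.
\end{lemma}

\begin{proof}
Consider the drifts $\mathsf D_a(q,\dot q)=(q+a\dot q,\dot q)$ and the kicks $\mathsf K_\phi(q,\dot q)=(q,\dot q-\phi(q))$. Let $c=16+\|h'\|_\infty$. The linear map $\mathsf D_{2/c}\mathsf K_{cq}$ has determinant $1$ and trace $0$, so its fourth power is the identity. Hence
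\[
\mathcal H=\mathsf D_1\mathsf K_{-h}=\mathsf D_1\,(\mathsf D_{2/c}\mathsf K_{cq})^3\,\mathsf D_{2/c}\,\mathsf K_{cq-h}.
\]
Every kick on the right has $\phi'\ge0$ and $\phi(0)=0$. It is the $C^1_{\rm loc}$ limit, as $\eps\to0$, of the time-$\eps$ map of $\ddot q=-\eps^{-1}\vartheta(s/\eps)\phi(q)$, where $\vartheta\in C_c^\infty(0,1)$ is a probability density. We concatenate these pulses with the drifts, whose total duration is $1+8/c\le3/2$. Finally we cut off $\partial_qg$ outside the range of the trajectories issued from $[-5,5]^2$.
\end{proof}

We extend $\sigma$ and $g$ periodically in $s$.

\subsection{Choice of the scales}

Let $p_n=10^n$, and define $\lambda_n$ by
\[
\frac{p_n}{\lambda_n}=\sum_{m=0}^n10^{(m-n)/2}\frac{p_m}{\sqrt{\Theta(p_m)}} .
\]
Since $\Theta$ is nondecreasing and \eqref{Osgood} fails, $\sum p_m\Theta(p_m)^{-1/2}<\infty$. Therefore
\begin{equation}\label{lambda}
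\sum_n\frac{p_n}{\lambda_n}<\infty,\qquad\lambda_n^2\le\Theta(\bar p)\max\{1,10p_n/\bar p\}^3\quad\text{for all }\bar p\ge1 .
\end{equation}
For the second bound, keep only the term with the largest $m\le n$ such that $p_m\le\bar p$. In particular $p_n/\lambda_n\to0$ and $\lambda_n\le Cp_n^{3/2}$. Set
\[
R_n=e^{-p_n},\qquad V_n=R_n^{-1/10},\qquad k_n=\lfloor68p_n/\ln(2A)\rfloor .
\]
We take $A$ so large that $200^{k_n}\le R_n^{-1/100}$. Define times $t_{n+1}<t_n'<t_n$, tending to $0$, by
\[
t_n'-t_{n+1}=1/p_n,\qquad t_n-t_n'=k_nL/\lambda_n .
\]
This is possible by \eqref{lambda}. The beam $n$ will meet its cloud during $[t_n',t_n]$, which consists of $k_n$ \emph{periods} of length $L/\lambda_n$.

We work on $[0,T]$ with $T=t_{n_0-1}$ and $n_0$ large, and we rescale time at the end. Constants $C$ may depend on $\Theta$, $A$ and $\sigma$, but not on $n$ or $n_0$. The constants in $O(1/A)$ are absolute. The symbol $o(1)$ refers to $n_0\to\infty$, uniformly in $n\ge n_0$; thus $T=o(1)$. We usually drop the index $n$ from $p,\lambda,R,V,k$. Powers of $p$ and $\lambda$ are absorbed by arbitrarily small powers of $1/R$.

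The size of the difference between the two solutions is described by a function $\mu$ with
\[
\mu(t_n)=R_n^7,\qquad\mu(t_n')=eR_{n+1}^7=eR_n^{70},
\]
and with $\ln\mu$ affine between these times. Let $P=|\ln\mu|$. On $[t_{n+1},t_n]$ we have $7p\le P\le70p$ and $\mu'\ge p\mu$. Hence, for $a\ge0$,
\begin{equation}\label{mu}
\int_0^t\mu P^{-a}\,ds\le70\,\mu(t)P(t)^{-a-1}.
\end{equation}
On $[t_n',t_n]$ we have $\mu'\ge\lambda\mu/C$, and $\mu$ is multiplied by at most $A/2$ in each period.

For level $n$, let $\nu=0$ on $[0,t_n']$ and $\nu=R^2$ on $[t_n,T]$. On $(t_n',t_n]$ let $\ln\nu$ be affine, with $\nu$ going from $R^{70}$ to $R^2$. Then $\nu$ is multiplied by a factor in $[2A,3A]$ in each period, and $R^5\nu\le\mu$. The separations allowed for the cloud and for the beam are
\[
\delta^c=\mu P^{-3/2}+\nu,\qquad
\delta^b=\begin{cases}\mu P^{-3/2},&t\le t_{n+1},\\ \mu P^{-10/3}+R^{4.05}\nu,&t>t_{n+1}.\end{cases}
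\]
Since $\mu(t_{n-1})=R^{0.7}$, we have $\delta^b\le\delta^c\le R^{1/2}$ on $[0,t_{n-1}]$. Finally, let
\[\sigma_n(t,y_1)=\sigma(\lambda(t-t_n'),y_1/R)\,\mathbf 1_{[t_n',t_n]}(t).\]

\subsection{A convex set and the associated fields}

Each level is described relative to a moving center $c_n$. Let $\mathcal K_n$ be the set of curves with $c_n(0)=ne_1$, $\dot c_n(0)=0$ and $|\ddot c_n|\le1$. Let $\Omega_n$ be the set of pairs $(Y^1,Y^2)$ of curves with $|\ddot Y^i|\le1$, which have the same initial position and the same initial velocity, both of size at most $3V$. These sets are compact in $C^1$. For a pair we write $\xi=(-1)^n(Y^2-Y^1)$.

Fix a constant $C_\sigma$, large in terms of $\sigma$. We call a pair \emph{fast} if there is a time $t_*\in[t_n',t_n]$ with
\[
Y_2^1(t_*)=0,\qquad|Y_1^1(t_*)|\le C_\sigma R,\qquad|\dot Y_1^1(t_*)|\le1,\qquad|\dot Y_2^1(t_*)-V|\le\lambda^2 .
\]
For positive measures $\pi^b,\pi^c$ on $\Omega_n$, let $\rho^{b,i}(t)$ and $\rho^{c,i}(t)$ be their images under $Y^i(t)$. Let $\mathcal C_n$ be the set of all $(\pi^b,\pi^c)$ with the following properties.
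\begin{itemize}
\item[(B1)] $\pi^b$-almost every pair is fast and satisfies $|\xi|\le\delta^b$ on $[0,t_{n-1}]$.
\item[(B2)] $\rho^{b,i}\le C_\sigma\lambda^2$ everywhere, and $\rho^{b,i}\le R^{1/3}$ where $|y_2|>R^{1/2}$.
\item[(B3)] $|\rho^{b,1}(t,y)-\lambda^2\sigma_n(t,y_1)|\le R^{0.04}$ for $t\in[t_n',t_n]$ and $|y|<R^{0.95}$.
\item[(C1)] $\pi^c$-almost every pair satisfies $|Y^1|\le p^2R$ on $[0,T]$ and $|\xi|\le\delta^c$ on $[0,t_{n-1}]$.
\item[(C2)] $\rho^{c,i}\le R^{1/2}$ for all $t$, and $\rho^{c,i}\le R^{2.98}$ for $t\le t_{n-1}'$.
\item[(C3)] $\int|\xi(t)|\,d\pi^c\le2\mu(t)$ for $t\le t_{n-1}$, and
\[\Big|\int\xi(t)\,d\pi^c-R^7p_{n-1}(t-t_n)e_1\Big|\le\frac{R^7}{100}\qquad\text{for }t\in[t_n,t_{n-1}'].\]
\end{itemize}
This set is convex and weakly-$*$ compact. We check below that it is not empty.

Fix a point of $\mathcal P=\prod_{n\ge n_0}(\mathcal C_n\times\mathcal K_n)$, and define
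\[
\rho_n^i=\rho_n^{b,i}+\rho_n^{c,i},\qquad E^i(t,x)=-\sum_n(K*\rho_n^i)(t,x-c_n(t)).
\]
The force on level $n$, in its own frame, is
\[
F^i(t,y)=E^i(t,c_n+y)-E^1(t,c_n)=-(K*\rho_n^i)(t,y)+G^i(t,y)-E^1(t,c_n),
\]
where $G^i$ is the field of the other levels. All curves of level $n$ satisfy $|Y_1^i|=o(1)$, so they stay in the strip $\Sigma=\{|y_1|\le1/4\}$. We put
\[
\Delta G=(-1)^n(G^2-G^1),\qquad\Delta^b=K*(\rho^{b,2}-\rho^{b,1}),\qquad\Delta^c=K*(\rho^{c,2}-\rho^{c,1}),
\]
and $\ell(\delta)=\delta\ln(e+1/\delta)$. Let $\Lambda(t,y)=\lambda^2$ if $|y_2|\le R^{1/5}$ and $\operatorname{dist}(t,[t_n',t_n])\le R^{1/2}$, and let $\Lambda=R^{1/3}$ otherwise. Then
\begin{equation}\label{Lambda}
\int\Lambda(t,Y(t))\,dt\le R^{1/4}.
\end{equation}
Here the integral is over $[0,T]$ if $Y$ belongs to a fast pair, and over $[0,T]\setminus[t_n',t_n]$ if $Y$ is an arbitrary curve.

\begin{lemma}\label{lem:fields}
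For $n_0$ large, the following holds at every point of $\mathcal P$.
\begin{itemize}
\item[(i)] $E^i$ is continuous and locally log-Lipschitz in $x$, $|E^i|\le1/2$, and $|K*\rho_n^i|\le R^{0.4}$. In $\Sigma$, the field $G^i$ is $1$-Lipschitz and $F^i$ has modulus of continuity $C\lambda^2\ell$.
\item[(ii)] In $\Sigma$ we have $|\Delta G|\le\mu\big(C(1+y_2^2)^{-1}+P^{-3/2}\big)$. For $t\in[t_{n+1},t_n']$ and $|y|\le2p^2R$,
\[|\Delta G-R^{70}p\,(t-t_{n+1})e_1|\le R^{70}/50 .\]
\item[(iii)] For $y,y'\in\Sigma$ with $|y-y'|\le R^{1/2}$,
\[|F^1(t,y)-F^1(t,y')|\le|y-y'|+C\Lambda(t,y)\,\ell(|y-y'|).\]
For $t\le t_{n-1}$ we have $|\Delta^b|\le C\Lambda\ell(\delta^b)$ and $|\Delta^c|\le CR^{1/2}\ell(\delta^c)$, and every fast pair satisfies
\[\int_0^t|\Delta^c(s,Y^2(s))|\,ds\le C\mu(t)/V+R^{4.07}\delta^c(t).\]
\item[(iv)] For $t\in[t_n',t_n]$, write $F^1(t,y)=-\lambda^2R\,g(\lambda(t-t_n'),y_1/R)\,e_1+\mathfrak e(t,y)$. Then $\mathfrak e(t,0)=0$, and
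\[|\mathfrak e(t,y)-\mathfrak e(t,y')|\le2|y-y'|+R^{100}\qquad\text{for }|y|,|y'|\le2p^2R.\]
\end{itemize}
\end{lemma}

\begin{proof}
We begin with the masses. Consider the fast pairs whose time $t_*$ lies in a given interval of length $R/V$. During that interval they all have $|Y^1|\le CR$, so their mass is at most $C\lambda^2R^2$ by (B2). Also $|\dot Y_2^1-V|\le2\lambda^2$ at all times. It follows that $\rho^{b,1}$ has
\begin{itemize}
\item total mass at most $C\lambda^2RV\le R^{0.89}$,
\item mass at most $C\lambda^2Rr$ in $B(0,r)$, for $r\ge R$,
\item mass at most $C\lambda^4R$ in each horizontal band of height $1$.
\end{itemize}
The mass of the cloud is at most $Cp^4R^{4.98}\le R^{4.9}$.

We shall use the following standard estimate. Suppose that two densities of mass $\mathfrak m$ have a coupling which moves points by at most $\delta$, and that both are at most $B$ on $B(y,r)$, with $4\delta\le r\le1$. Then
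\begin{equation}\label{loglip}
|K*(\rho-\rho')(y)|\le C(B+\mathfrak m r^{-2})\,\ell(\delta).
\end{equation}
To see this, integrate $|K|$ for the points within $2\delta$ of $y$, and use the mean value theorem for the others. When $\rho'$ is a translate of $\rho$, this gives a modulus of continuity.

\medskip
(i) This follows from \eqref{loglip}, the bound $\|K*\rho\|_\infty^2\le C\|\rho\|_1\|\rho\|_\infty$, and the fact that the other levels have total mass $o(1)$ and lie at distance at least $1/2$ from $c_n+\Sigma$.

\medskip
(ii) By the bound on bands, the beam $m$ contributes at most $C\lambda_m^4R_m\sup|\xi|$ to $|\Delta G|$. This is at most $R_m^{0.04}\mu P^{-3/2}$. Indeed, for $t\le t_{m-1}$ we use (B1), together with $R_m^5\nu\le\mu$ and the fact that $P\le70p_m$ where $\nu\ne0$. For later times we use $|\xi|\le1$ and $\mu\ge R_m^{0.7}$.

The cloud $m$ contributes at most $C(1+y_2^2)^{-1}\int|\xi|\,d\pi_m^c$. By the mass bound, this integral is at most $R_m\mu$ unless $t\in(t_m',t_{m-1})$. That happens for at most two values of $m$, and for those we use (C3). Summing over $m$ gives the first estimate.

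For $t\in[t_{n+1},t_n']$, all contributions except that of the cloud $n+1$ add up to $o(\mu)$. This cloud lies at $e_1+o(1)$ relative to $c_n+y$, and $\nabla K(-e_1)=\operatorname{diag}(-1,1)$. So it contributes $\operatorname{diag}(1,-1)\int\xi\,d\pi_{n+1}^c+o(\mu)$. The second estimate follows from (C3) at level $n+1$.

\medskip
(iii) The pointwise bounds follow from (B2), (C2) and \eqref{loglip} with $r=R^{1/5}/2$. For $|y|\ge1$, (C3) gives $|\Delta^c|\le C\mu/|y|^2$. A fast pair can have $|Y^2|\le1$ only at times in $[t_{n+1},t_{n-1}']$. At such times both clouds lie in $B(0,2p^2R)$ and have density at most $R^{2.98}$, so that
\[|\Delta^c|\le\frac{Cp^5R^{4.98}\delta^c}{R^2+|y|^2}.\]
We integrate these two bounds in time, using $\dot Y_2^2\ge V/2$.

\medskip
(iv) Let $\bar\rho(x)=\lambda^2\sigma_n(t,x_1)$ and $s=\lambda(t-t_n')$. Integrating first in $x_2$, we find
\[
\int\big(K(y-x)-K(y'-x)\big)\bar\rho(x)\,dx=\lambda^2R\,\big(g(s,y_1/R)-g(s,y_1'/R)\big)e_1 .
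\]
We now replace $\bar\rho$ by $\rho_n^1$. Inside $B(0,R^{0.95})$ the error is at most $CR^{0.04}\ell(|y-y'|)$, by (B3) and (C2). Both densities have mass at most $C\lambda^2Rr$ in $B(0,r)$, so a dyadic sum bounds the error outside by $C\lambda^2R^{0.05}|y-y'|$. The two errors add up to at most $|y-y'|+R^{100}$. It remains to add the $1$-Lipschitz field $G^1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:non} completed}

We define a map on $\mathcal P$. The new center of level $n$ is given by $\ddot{\tilde c}_n=E^1(t,c_n(t))$, with the initial conditions of $\mathcal K_n$. By (i), it belongs to $\mathcal K_n$. Also by (i), each equation $\ddot Y=F^i(t,Y)$ has a unique flow, which preserves volume. Let $Y^i(t,z)$ be the solution with initial condition $z\in\R^4$. The new measures $\tilde\pi^b,\tilde\pi^c$ are the images under $z\mapsto(Y^1,Y^2)$ of two functions $f^b,f^c$, which we now define.

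Fix a smooth probability density $\phi\le1$ supported in $(-1,1)$. If the pair issued from $z$ is fast, set
\[
f^b(z)=\sigma_n\big(t_*,Y_1^1(t_*)\big)\,\phi\big(\dot Y_1^1(t_*)\big)\,\phi\Big(\frac{\dot Y_2^1(t_*)-V}{\lambda^2}\Big),
\]
and otherwise set $f^b(z)=0$.

For the cloud we use the rescaled trajectory $q(s)=R^{-1}Y^1(t_n'+s/\lambda)$. Choose continuous functions $\chi,\chi_0$ with values in $[0,1]$, such that $\chi=1$ on $\bigcup_lI_l^7$, $\supp\chi\subset\bigcup_lI_l^8$, $\chi_0=1$ on $[-\frac12,\frac12]^3$ and $\supp\chi_0\subset[-1,1]^3$. Set
\[
f^c=\theta\,\Psi,\qquad\Psi(z)=\chi_0\big(\dot q_1(0),q_2(0),\dot q_2(0)\big)\prod_{j=0}^{k-1}\chi\big(q_1(jL)\big).
\]
The number $\theta>0$ is chosen in \eqref{norm} below. In Steps 1 to 5 we show that $(\tilde\pi^b,\tilde\pi^c)\in\mathcal C_n$.

\paragraph{Step 1. Separation at early times.} Consider a pair of trajectories which stays in $\Sigma$, and let $\delta\in\{\delta^b,\delta^c\}$. We split the segment $[Y^2,Y^1]$ at distance $\min(\delta,|\xi|)$ from $Y^2$. For $t\le t_{n-1}$, (i) and (iii) give
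\begin{equation}\label{sep}
|\ddot\xi-\Delta G|\le\delta+C\Lambda\ell(\delta)+|\Delta^c|+C\lambda^2\ell\big((|\xi|-\delta)_+\big),
\end{equation}
where the fields and $\Lambda$ are evaluated at $Y^2$. Suppose that, on an initial time interval, the double time integral of $|\Delta G|$ plus the first three terms on the right is at most $\delta$. Then Osgood's lemma, applied to $(|\xi|-\delta)_+$, shows that $|\xi|\le\delta$ on that interval.

Take $\delta=\delta^c$ and $t\le t_n'$. The three terms are at most $C(1+\Lambda)\mu P^{-1/2}$, and $\Lambda\le1$ except during the last $R^{1/2}$ units of time. Also $|\Delta G|\le C\mu$. By \eqref{mu}, the double integral is at most $C\mu P^{-2}\le\delta^c$. Hence, on $[0,t_n']$,
\begin{equation}\label{early}
|\xi|\le\delta^c,\qquad|\dot\xi|\le C\mu P^{-1},\qquad\Big|\xi(t)-\int_0^t(t-s)\,\Delta G\,ds\Big|\le C\mu P^{-5/2}.
\end{equation}

\paragraph{Step 2. The beam.} Take a fast pair and $\delta=\delta^b$. Step 1 covers $t\le t_{n+1}$. For $t\in(t_{n+1},t_{n-1}]$ we use (ii), (iii), \eqref{mu} and \eqref{Lambda}. The double integrals of $|\Delta G|$, $\delta$, $\Lambda\ell(\delta)$ and $|\Delta^c|$ are respectively at most
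\[
C\mu\big(V^{-1}+P^{-7/2}\big),\quad C\mu P^{-7/2}+T^2R^{4.05}\nu,\quad CR^{1/4}\big(\mu+pR^{4.05}\nu\big),\quad C\mu V^{-1}+R^{4.07}\delta^c .
\]
Each of these is $o(\delta^b)$. This proves (B1).

We have $f^b\le\|\sigma\|_\infty$, and in both flows the velocities satisfy $|v_1|\le2$ and $|v_2-V|\le2\lambda^2$. This gives the first part of (B2).

For the second part, let $Y,Y'$ be two beam trajectories of the same force $F^i$. Suppose that at time $t$ they are at the same point $y$, with $|y_2|>R^{1/2}$, and that their velocities differ by $ae_1$. By (i), $\omega=Y-Y'$ satisfies $|\ddot\omega|\le|\omega|+2R^{0.4}$. Hence
\[
|\omega(s)-(s-t)ae_1|\le\tfrac1{10}|s-t|\,\big(|a|+R^{0.4}\big).
\]
Let $t_*$ be the time attached to the pair containing $Y$. By (B1), $|Y(t_*)|\le CR$, so $|t-t_*|\ge R^{0.6}/C$. By (B1) again, $|Y_1'|\le CR+C|Y_2'|/V$ at all times. Thus $|\omega_1(t_*)|\le CR+C|\omega_2(t_*)|/V$, and we conclude that $|a|\le CR^{0.4}$. So for each $v_2$, the possible values of $v_1$ at $(t,y)$ lie in an interval of length $CR^{0.4}$. The density is therefore at most $C\lambda^2R^{0.4}\le R^{1/3}$.

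Finally, let $|y|<R^{0.95}$. A trajectory through $(t,y)$ with velocity in the range above meets $\{y_2=0\}$ within a time $CR^{1.05}$. So the function transported by $F^1$ equals
\[\sigma_n(t,y_1)\,\phi(v_1)\,\phi((v_2-V)/\lambda^2)+O(R^{0.05}).\]
Integration in $v$ gives (B3).

\paragraph{Step 3. Position and volume of the cloud.} By (iv), as long as $|q|\le2p^2$,
\begin{equation}\label{resc}
|\ddot q+g(s,q_1)e_1|\le2\lambda^{-2}|q|+R^{99}.
\end{equation}
Suppose that $(\dot q_1,q_2,\dot q_2)(0)\in[-1,1]^3$, and that $q_1\in\bigcup_lI_l^8$ at the beginning of each of the first $j\le k$ periods. Since $kL=o(\lambda)$, induction and \eqref{resc} give the following during these periods:
\begin{itemize}
\item $|q_1|+|\dot q|\le C$ and $|q_2|\le Ck$, so that the right-hand side of \eqref{resc} is $o(1)$;
\item over each period, $(q_1,\dot q_1)$ evolves by $\mathcal H$, up to $1/5$ in each component;
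\item $|\dot q_1|\le3$ at the beginning of each period.
\end{itemize}
The last point holds because the two components of $\mathcal H(q,\dot q)$ differ by $q$.

In particular, on $\supp\Psi$ we have $|Y^1|+|\dot Y^1|\le C\lambda R$ during $[t_n',t_n]$. Outside this interval we use $F^1(t,0)=0$, (iii) and \eqref{Lambda}, and obtain
\begin{equation}\label{conf}
|Y^1|+|\dot Y^1|\le C\lambda R\le p^2R\qquad\text{on }[0,T].
\end{equation}

Next we compare a trajectory as above with a second trajectory, of $F^1$ or of $F^2$, during one period. Let $\xi$ be their difference, up to sign. Let $\zeta$ and $\zeta^+$ be the values of $(\xi,\dot\xi/\lambda)\in\R^4$ at the beginning and at the end of the period, and let $u$ be the first coordinate of $\zeta$. If $|\zeta|_\infty\le R/A$, then
\begin{equation}\label{step}
|\zeta^+-Au\,(e_1,e_1)|_\infty\le4|\zeta|_\infty+C\lambda^{-2}\big(R^{100}+\sup|F^2-F^1|\big).
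\end{equation}
The supremum is over $\Sigma$ and the period, and it is omitted if both trajectories follow $F^1$.

Indeed, for the system $\ddot q=-g(s,q_1)e_1$ the left-hand side is at most $3|\zeta|_\infty$, by Lemma \ref{lem:model} and because $h'=A$ on $I_l^9$. The rescaled forces differ from that of this system by $o(1)$. So the difference quotient of $g$ along the two trajectories changes by $o(1)$. The remaining terms are bounded by (iv) and Gr\"onwall's lemma. The same argument bounds $(\xi,\dot\xi/\lambda)$ during the period by $C$ times the right-hand side of \eqref{step}.

Now fix $(\dot q_1,q_2,\dot q_2)(0)\in[-\frac12,\frac12]^3$ and a word $(l_0,\dots,l_{k-1})$. If $q_1(jL)$ is the right or left endpoint of some $I_l^6$, then $q_1((j+1)L)$ is respectively larger than $1$ or smaller than $-1$. Applying the intermediate value theorem on nested intervals, we find $q_1(0)$ such that $q_1(jL)\in I_{l_j}^6$ for all $j<k$. If we change $q_1(0)$ by at most $(3A)^{-k}$, then \eqref{step} shows that $q_1(jL)$ changes by at most $(3A)^{j-k}$, and so stays in $I_{l_j}^7$. Different words thus give disjoint intervals on which $\Psi=1$. There are at least $(A/15)^k$ words. Undoing the scaling, we get
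\begin{equation}\label{vol}
\int\Psi\,dz\ge45^{-k}\lambda^2R^4 .
\end{equation}

\paragraph{Step 4. Amplification.} Let $z\in\supp\Psi$. Let $\zeta_j$ be the value of $(\xi,\dot\xi/\lambda)$ after $j$ periods, and let $u_j$ be its first coordinate.

We evaluate \eqref{early} at $t_n'$. The interval $[0,t_{n+1}]$ contributes $o(R^{70}p^{-2})$ to the integral, because $\mu'\ge\lambda_{n+1}\mu/C$ on $[t_{n+1}',t_{n+1}]$ and $\mu\le eR^{700}$ before. By (ii), the interval $[t_{n+1},t_n']$ contributes $R^{70}p^{-2}e_1/6$, up to an error $R^{70}p^{-2}/100$. Also $\dot\xi/\lambda=o(R^{70}p^{-2})$. Hence
\begin{equation}\label{ind}
\tfrac1{10}(A/2)^j\le p^2R^{-70}u_j\le(2A)^j,\qquad|\zeta_j|_\infty\le2u_j
\end{equation}
holds for $j=0$.

Assume \eqref{ind} for some $j<k$. Then $u_j\le p^{-2}R^2$, so \eqref{step} applies. During the next period we have $\mu\le Cp^2u_j$ and $\nu\le C6^kp^2u_j$. By (ii) and (iii),
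\[
\frac{R^{100}+|F^2-F^1|}{\lambda^2}\le C\Big(\frac{\mu}{\lambda^2}+p\,\delta^b+pR^{1/2}\delta^c\Big)\le C\Big(\frac{p^2}{\lambda^2}+p^{-1/3}\Big)u_j=o(u_j).
\]
Thus $|\zeta_{j+1}-Au_j(e_1,e_1)|_\infty\le9u_j$, which gives \eqref{ind} for $j+1$. During this period, $|\xi|\le Cu_j\le\delta^c$ and $|\dot\xi|\le R$. At the final time we obtain
\begin{equation}\label{end}
\big(\xi,\dot\xi/\lambda\big)(t_n)=u_k\big((e_1,e_1)+O(1/A)\big),\qquad C^{-1}4^{-k}p^{-2}R^2\le u_k\le p^{-2}R^2 .
\end{equation}
We choose $\theta$ so that
\begin{equation}\label{norm}
\theta\int\lambda u_k\,\Psi\,dz=R^7p_{n-1}.
\end{equation}
By \eqref{vol} and \eqref{end}, $\theta\le C(p/\lambda)^3\,180^kR\le R^{0.99}$.

\paragraph{Step 5. The displacement passed to the next level.} On $[t_n,t_{n-1}]$, as long as $|\xi|\le\delta^c$, (ii) and (iii) give $|\ddot\xi|\le|\xi|+C\mu+Cp\Lambda\delta^c$. We use \eqref{mu}, \eqref{Lambda}, \eqref{end} and the fact that $pR^{1/4}\nu=o(u_k)$. This yields
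\begin{equation}\label{late}
\xi(t)=u_k\big(1+\lambda(t-t_n)\big)\big(e_1+O(1/A)\big)+O(\mu P^{-2}).
\end{equation}
Since $\lambda u_k=o(R^2)$, the right-hand side is $o(\delta^c)$. Hence \eqref{late} holds on the whole interval, and together with \eqref{conf} we get (C1).

The same inequality gives $|\dot\xi|\le R$ up to time $t_{n-1}'$. So the velocities of both clouds are at most $2p^2R$ until that time, and at most $1$ afterwards. As $f^c\le R^{0.99}$, we get (C2), and the mass of $\tilde\pi^c$ is at most $R^{4.9}$.

We integrate \eqref{late} against $\tilde\pi^c$ and use \eqref{norm}. Since $p_{n-1}=o(\lambda)$ and $\mu(t)\ge R^7(1+p_{n-1}(t-t_n))$, both parts of (C3) follow for $t\ge t_n$, provided $A$ is large. During the period that starts after $j$ periods, we have $|\xi|\le C(A/2)^{j-k}u_k$ and $\mu\ge(A/2)^{j-k}R^7$. So $\int|\xi|\,d\tilde\pi^c=o(\mu)$ there, by \eqref{norm}. For $t\le t_n'$ we use \eqref{early}. This proves (C3).

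\paragraph{Step 6. Conclusion.} The set $\mathcal C_n$ is not empty. Step 2 with $F^1=F^2=0$ provides a measure $\pi^b$. For $\pi^c$, take constant curves $Y^1$ distributed uniformly on $B(0,R)$, with total mass $R^5$, and $\xi(t)=R^2\vartheta(p_{n-1}(t-t_n))e_1$. Here $\vartheta:\R\to[0,1]$ is a fixed smooth function which vanishes on $(-\infty,0]$, equals $1$ on $[1,\infty)$, and is within $1/100$ of the identity on $[0,1]$.

Our map is continuous. Convergence in $\mathcal P$ implies locally uniform convergence of $E^1$ and $E^2$, by the density bounds and (i). The flows then converge, because the log-Lipschitz bounds are uniform on bounded sets. For each $n$, the functions $f^b$ and $\Psi$ converge pointwise and boundedly, with supports in a fixed compact set, and $\theta$ converges.

By the Schauder-Tychonoff theorem there is a fixed point. At this point $\ddot c_n=E^1(t,c_n)$, so the curves $c_n+Y^i$ are characteristics of $E^i$. Let
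\[
f_0(x,v)=\sum_{n\ge n_0}(f_n^b+f_n^c)(x-ne_1,v),
\]
and let $f^i(t)$ be its image under the flow of $E^i$. The density of $f^i$ is $\rho^i=\sum_n\rho_n^i(t,\cdot-c_n)$, so $f^1$ and $f^2$ both solve \eqref{VP}.

They are bounded, since the levels occupy disjoint strips. The moment of order $8$ is at most $C\sum R_n^{0.89}V_n^8<\infty$. At time $t_{n-1}'$, the ball $B(c_n,1/4)$ contains the cloud $n$ and nothing else. By (C3), this cloud has different centers of mass in the two solutions. Hence $f^1\ne f^2$ at arbitrarily small times.

For $\bar p\ge1$, (B2), (C2) and \eqref{lambda} give
\begin{align*}
\|\rho^i\|_{\bar p}^{\bar p}\le\sum_n(C\lambda_n^2)^{\bar p}R_n^{0.8}
&\le\sum_n\Big(C\,\Theta(\bar p)\max\{1,10p_n/\bar p\}^3e^{-0.4p_n/\bar p}\Big)^{\bar p}R_n^{0.4}\\
&\le(C\,\Theta(\bar p))^{\bar p}.
\end{align*}
Finally, $f^i(at,x,v/a)$ is again a solution of \eqref{VP}, with density $a^2\rho^i(at,x)$. For small $a>0$, these two solutions satisfy \eqref{Theta} and are defined on any prescribed time interval. \qed

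\begin{thebibliography}{99}
\bibitem{AC} L. Ambrosio and G. Crippa, Continuity equations and ODE flows with non-smooth velocity, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 144 (2014).
\bibitem{Ar} A. A. Arsenev, Global existence of a weak solution of Vlasov's system of equations, \emph{USSR Comput. Math. Math. Phys.} 15 (1975).
\bibitem{CP} F. Castella and B. Perthame, Estimations de Strichartz pour les \'equations de transport cin\'etique, \emph{C. R. Acad. Sci. Paris S\'er. I} 322 (1996).
\bibitem{Ch} H. Choi, Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity, arXiv:2610.37653.
\bibitem{CISS} G. Crippa, M. Inversi, C. Saffirio and G. Stefani, Existence and stability of weak solutions of the Vlasov-Poisson system in localised Yudovich spaces, \emph{Nonlinearity} 37 (2024), 095015.
\bibitem{Do} R. L. Dobrushin, Vlasov equations, \emph{Funct. Anal. Appl.} 13 (1979).
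\bibitem{GS} R. Glassey and W. Strauss, Singularity formation in a collisionless plasma could occur only at high velocities, \emph{Arch. Ration. Mech. Anal.} 92 (1986).
\bibitem{HM} T. Holding and E. Miot, Uniqueness and stability for the Vlasov-Poisson system with spatial density in Orlicz spaces, arXiv:1703.03046.
\bibitem{HQSZ} T. Y. Hou, X. Qin, P. Song and W. Zhang, A sharp uniqueness-nonuniqueness dichotomy for neutral vortex arrays in 2D Euler equations, arXiv:2610.40552.
\bibitem{HWX} F. Huang, J. Wu and H. Xiong, Sharp nonuniqueness for the three-dimensional Vlasov-Poisson system, arXiv:2612.09784.
\bibitem{Ia} M. Iacobelli, A new perspective on Wasserstein distances for kinetic problems, \emph{Arch. Ration. Mech. Anal.} 244 (2022), 27--50.
\bibitem{IJ} M. Iacobelli and J. Junn\'e, Stability estimates for the Vlasov-Poisson system in $p$-kinetic Wasserstein distances, \emph{Bull. Lond. Math. Soc.} 56 (2024), 2250--2267.
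\bibitem{JR} J. Junn\'e and A. Rege, Stability estimates in kinetic Wasserstein distances for the Vlasov-Poisson system with Yudovich density, arXiv:2503.07122.
\bibitem{LS} L. Lafleche and C. Saffirio, Uniqueness criteria for the Vlasov-Poisson system and applications to semiclassical analysis, arXiv:2303.10634.
\bibitem{LP} P.-L. Lions and B. Perthame, Propagation of moments and regularity for the 3-dimensional Vlasov-Poisson system, \emph{Invent. Math.} 105 (1991).
\bibitem{Lo} G. Loeper, Uniqueness of the solution to the Vlasov-Poisson system with bounded density, \emph{J. Math. Pures Appl.} 86 (2006).
\bibitem{Mi} E. Miot, A uniqueness criterion for unbounded solutions to the Vlasov-Poisson system, \emph{Comm. Math. Phys.} 346 (2016).
\bibitem{Ng} Q.-H. Nguyen, Local well-posedness for Vlasov-Poisson with $L^{d+}$ initial density and fractional velocity regularity, arXiv:2607.24400.
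\bibitem{Pf} K. Pfaffelmoser, Global classical solutions of the Vlasov-Poisson system in three dimensions for general initial data, \emph{J. Differential Equations} 95 (1992).
\bibitem{UO} S. Ukai and T. Okabe, On classical solutions in the large in time of two-dimensional Vlasov's equation, \emph{Osaka J. Math.} 15 (1978).
\end{thebibliography}

\end{document}
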